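\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sm}{\mathsf m}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

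\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\title{Finite index and spectral gaps in chiral conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the conformal nets for which the Jones--Wassermann subfactor of every irreducible representation has finite index. They are the tensor products of a rational net with finitely many copies of the $U(1)$ current net. We also show that a conformal net is rational if and only if it is strongly additive and the lowest weights of its non-trivial irreducible representations are bounded away from zero, and that neither condition can be omitted. The rationality of the WZW nets is a special case, obtained without computing any fusion product. The main tool is an energy inequality: on a half circle, a vector state of any representation is realized in the vacuum sector with at most twice the energy.
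\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A representation $\pi$ of a conformal net $\cA$ assigns to an interval $I$ the \emph{Jones--Wassermann subfactor} $\pi_I(\cA(I))\subset\pi_{I'}(\cA(I'))'$. The net is \emph{rational} if it has finitely many irreducible representations and their subfactors have finite index. Its representations then form a modular tensor category \cite{KLM,LX}.

Finiteness of the index has always been the hard part of this definition. For the WZW nets it was proved in special cases by Wassermann \cite{Wa}, Toledano Laredo \cite{TL} and Gui \cite{Gui1}, and for all simple Lie algebras and all positive integer levels by Tener \cite{Ten}; see also \cite{Gui2}. A recent preprint \cite{OAI} extends the result to the net of every simple unitary strongly rational vertex operator algebra (VOA). These theorems give sufficient conditions, and they draw on the fusion theory of a VOA. We find the exact range in which their conclusion about subfactors holds. Let $\cU$ denote the $U(1)$ current net.

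\begin{thmalpha}\label{thm:A}
The following are equivalent for a conformal net $\cA$.
\begin{enumerate}
\item The Jones--Wassermann subfactor of every irreducible representation of $\cA$ has finite index.
\item $\cA\cong\cU^{\otimes N}\otimes\cB$ for some $N\ge0$ and some rational conformal net $\cB$.
\end{enumerate}
In this case the indices take only finitely many values.
\end{thmalpha}

The closest earlier result is the dichotomy of Longo and Xu \cite{LX}: a net satisfying (1) is either rational or has uncountably many irreducible sectors. Theorem \ref{thm:A} says that the second alternative arises only from a free boson tensor factor. Irreducible sectors of infinite index had been found in particular families \cite{Car1,Car2,LX}. It now follows that every non-rational net without such a factor has one.

Our second result is a necessary and sufficient condition for rationality which mentions neither indices nor VOAs. Write $h_\pi$ for the lowest eigenvalue of $L_0$ in an irreducible representation $\pi$. We say that $\cA$ has a \emph{gap} if there is an $\varepsilon>0$ such that $h_\pi\ge\varepsilon$ for every irreducible $\pi$ other than the vacuum representation.

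\begin{thmalpha}\label{thm:B}
A conformal net is rational if and only if it is strongly additive and has a gap. Neither condition can be omitted.
\end{thmalpha}

Both conditions are known for the WZW nets independently of any fusion computation, so Theorem \ref{thm:B} contains Theorem A of \cite{Ten}. One might hope that a gap alone implies rationality. We disprove this with the $\mathcal W_3$ nets of central charge $c>2$. For strongly additive nets it is even enough to examine a single weight.

\begin{coralpha}\label{cor:C}
A strongly additive conformal net with no irreducible representation of lowest weight exactly $1$ is rational.
\end{coralpha}

\subsubsection*{Energy and the natural cone}

The semigroup $e^{-sL_0}$ preserves the natural cone of the algebra of a half circle. This follows from an identity of Schroer and Wiesbrock proved in \cite{BDL}. We extend the property to local pieces of the stress-energy tensor, and deduce that replacing a vector by its absolute value costs at most a factor of two in energy. This deduction is the Beurling--Deny argument for noncommutative Dirichlet forms \cite{DL}, known in statistical mechanics from \cite{KLS}. The idea of moving energy inequalities between sectors by cutting $L_0$ into local pieces comes from \cite{Wei}.

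\subsubsection*{Limits of representations}

The energy inequality allows us to take limits of arbitrary sequences of representations. We apply it first to the representation attached to a two-interval inclusion, which is the annulus sector of \cite{KLM,LX,BDH} seen from one boundary circle. For a strongly additive net this representation approximates the vacuum, so in the presence of a gap it contains the vacuum. This gives Theorem \ref{thm:B}, in analogy with the compactness of amenable groups with property (T).

We apply it next to irreducible representations whose lowest weights tend to zero. The limit contains a vector of weight one, which plays the role of the cocycle that exists when the trivial representation of a group is not isolated \cite{Sha}. If all irreducible sectors have finite index, this vector lies in the vacuum sector and generates a copy of $\cU$. This gives Theorem \ref{thm:A}, which may be compared with Moore's description of the groups whose irreducible representations are finite-dimensional \cite{Moo}.

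\subsubsection*{Structure of the article}

Section \ref{sec:background} states the results that we quote. Section \ref{sec:positivity} proves the energy inequality and constructs limits of representations. Section \ref{sec:main} proves Theorem \ref{thm:A}, the equivalence in Theorem \ref{thm:B}, and Corollary \ref{cor:C}. Section \ref{sec:applications} treats examples, shows that both conditions in Theorem \ref{thm:B} are needed, and records what remains open.

\section{Background}\label{sec:background}

Inner products are linear in the second variable. For a self-adjoint operator $X$ which is bounded below, $\ip{X}_\xi\in(-\infty,\infty]$ denotes the first moment of its spectral measure at $\xi$.

\subsection{Conformal nets}

An interval is a non-empty, non-dense, open, connected subset of $S^1$, and $I'$ is the interior of the complement of $I$. A conformal net \cite{CKLW} is an isotone and local family of von Neumann algebras $\cA(I)$ on a separable Hilbert space $\cH_0$. It is covariant under a strongly continuous positive energy projective representation $U$ of $\Diff(S^1)$, with $U(g)\in\cA(I)$ when $g$ is supported in $I$. There is a M\"obius invariant unit vector $\Omega$, unique up to phase, and it is cyclic. We write $\omega$ for the vacuum state and $\alpha_g=\Ad U(g)$. The trivial net $\cH_0=\C$ counts as rational and is excluded from the proofs.

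We use Haag duality, the Reeh--Schlieder theorem and additivity without comment. The $\cA(I)$ are type III factors, and the algebras of a sequence of intervals shrinking to a point have intersection $\C$ \cite{GF}. Two further properties hold automatically.
\begin{itemize}
\item The split property \cite{MTW}: if $I_1$ and $I_2$ have disjoint closures, then $x_1x_2\mapsto x_1\otimes x_2$ extends to an isomorphism $\cA(I_1)\vee\cA(I_2)\cong\cA(I_1)\mathbin{\bar\otimes}\cA(I_2)$.
\item The eigenspaces of $L_0$ on $\cH_0$ are finite-dimensional \cite[Thm.~B]{HT2}.
\end{itemize}
The net is \emph{strongly additive} if $\cA(I)=\cA(I_1)\vee\cA(I_2)$ whenever $I_1,I_2$ are obtained by removing a point from $I$.

For real $f\in C^\infty(S^1)$, the operator $T(f)=\sum\hat f(n)L_n$ is essentially self-adjoint on $C^\infty(L_0)$, and we use the same symbol for its closure. It is affiliated with $\cA(I)$ if $\supp f\subset I$, and $U(g)T(f)U(g)^*-T(g_*f)$ is a scalar. If $f\ge0$ then $T(f)\ge-C_f$ for a constant $C_f$ \cite{FH}.

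Let $I_\pm$ be the upper and lower half circles and $r(z)=\bar z$. Let $J$ and $\Delta$ be the modular conjugation and modular operator of $(\cA(I_+),\Omega)$. The Bisognano--Wichmann theorem gives $J\cA(I)J=\cA(rI)$ and $JL_nJ=L_n$ \cite{GF,CKLW,HT1}. Hence $JT(f)J=T(f\circ r)$, and $JU(g)J=U(rgr)$ up to phase. There is a one-parameter group of M\"obius transformations $\delta_s$, with $\delta_sI_+\subset I_+$ for $s\ge0$, such that \cite{BDL}
\begin{equation}\label{eq:SW}
e^{-sL_0}\Delta^{1/4}x\Omega=\Delta^{1/4}\alpha_{\delta_s}(x)\Omega\qquad(x\in\cA(I_+),\ s\ge0).
\end{equation}

By \cite[Thm.~A]{HT1}, the finite energy vectors form a unitary VOA $V$ whose smeared fields generate $\cA$. We need only the weight one space $V_1$. A vector $j\in V_1$ has modes $j_k$ with $j_{-k}\Omega=L_{-1}^{k-1}j/(k-1)!$ for $k\ge1$ and $j_0\Omega=0$. It can be written as $j'+ij''$, where $j'$ and $j''$ are \emph{Hermitian}, meaning that the $k$-th and $(-k)$-th modes are adjoint. For Hermitian $j$ and real $f$, the operator $j(f)=\sum\hat f(k)j_k$ is essentially self-adjoint on $C^\infty(L_0)$ \cite[\S6]{CKLW}. It is affiliated with $\cA(I)$ if $\supp f\subset I$.

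The following notation is fixed throughout. Let $B_1$ and $B_2$ be the intervals of length $\pi/2$ centered at $1$ and $-1$, and put
\[
K_\pm=B_1\cup I_\pm\cup B_2 .
\]
Choose smooth non-negative functions with $f_1+f_2+f_++f_-=1$ and
\[
\supp f_k\subset B_k,\qquad \supp f_\pm\subset I_\pm,\qquad f_k\circ r=f_k,\qquad f_-=f_+\circ r .
\]

\subsection{Representations and monodromy}\label{sec:reps}

A representation $\pi$ is a compatible family of normal unital representations $\pi_I$ of the $\cA(I)$ on a separable Hilbert space $\cH_\pi$. Every representation is a direct integral of irreducible ones \cite[App.~C]{KLM}.

The unitaries $\pi_I(U(g))$ assemble to a representation $U^\pi$ of a central extension of the universal cover of $\Diff(S^1)$, under which $\pi$ is covariant \cite{DFK,Hen}. Each $U^\pi(g)$ is a finite product of operators $\pi_I(u)$, where the intervals $I$ and the unitaries $u$ do not depend on $\pi$. In particular, intertwiners of representations intertwine the $U^\pi$. For small $\theta$ one can write
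\begin{equation}\label{eq:rot}
e^{i\theta L_0^\pi}=\pi_{K_+}(u_+)\,\pi_{K_-}(u_-).
\end{equation}
The generator $L_0^\pi$ is positive \cite{Wei}. If $\pi$ is irreducible then $e^{2\pi iL_0^\pi}$ is a scalar, so the spectrum of $L_0^\pi$ lies in $h_\pi+\Z_{\ge0}$.

The self-adjoint generators $T^\pi(f)$ of $U^\pi$ are defined on $C^\infty(L_0^\pi)$ and depend linearly on $f$ there. They satisfy $T^\pi(1)=L_0^\pi$, and $T^\pi(f)=\pi_I(T(f))$ if $\supp f\subset I$. For irreducible $\pi$ see \cite[App.~A]{Car2}; the general case follows by disintegration. Consequently
\begin{equation}\label{eq:sum}
\ip{L_0^\pi}_\xi=\ip{T^\pi(f_1)}_\xi+\ip{T^\pi(f_2)}_\xi+\ip{T^\pi(f_+)}_\xi+\ip{T^\pi(f_-)}_\xi\qquad\text{for all }\xi\in\cH_\pi .
\end{equation}
Indeed, the right side is a closed semibounded form. Its self-adjoint operator extends the restriction of $L_0^\pi$ to the core $C^\infty(L_0^\pi)$, and so equals $L_0^\pi$.

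We use the standard theory of localized endomorphisms \cite{FRS,GL}. Every representation is equivalent to one localized in a given interval $D$, meaning that it acts on $\cH_0$ and is the identity on $\cA(D')$. Localized representations can be composed. If $\rho$ is irreducible, localized in $D$ and of finite index $d^2$, it has a conjugate $\bar\rho$ localized in $D$, and Frobenius reciprocity holds. There are isometries $s,t\in\cA(D)$ with
\begin{equation}\label{eq:conj}
t\in\Hom(\id,\rho\bar\rho),\qquad s\in\Hom(\id,\bar\rho\rho),\qquad \rho(s^*)t=d^{-1}.
\end{equation}

Fix intervals $D_k$ with closures in $B_k\cap I_-$, for $k=1,2$. Given a representation $\rho$, choose copies $\rho_k$ localized in $D_k$ and a unitary $u\in\Hom(\rho_1,\rho_2)$. By Haag duality, $u$ lies in both $\cA(K_+)$ and $\cA(I_-)$. The \emph{monodromy}
\[
\sm(\pi,\rho)=\pi_{K_-}(u)^*\,\pi_{K_+}(u)
\]
is the double braiding of $\pi$ and $\rho$, and it commutes with the representation $\pi\rho_1$ \cite{FRS}. The condition $\sm(\pi,\rho)=1$ does not depend on the choices and is symmetric in $\pi$ and $\rho$. To see the symmetry, localize $\pi$ between $B_1$ and $B_2$ in $I_+$, and let $v$ transport it to the corresponding place in $I_-$; then $\sm(\pi,\rho)=u^*v^*uv$.

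We quote two results on rationality.
\begin{itemize}
\item A net is rational if and only if it is strongly additive and the two-interval inclusion has finite index \cite{KLM,LX}. This is the inclusion $\cA(I_1)\vee\cA(I_3)\subset(\cA(I_2)\vee\cA(I_4))'$, where $I_1,\dots,I_4$ are the consecutive components of the complement of four points.
\item A net with at most countably many irreducible sectors, all of finite index, is rational \cite{LX}.
\end{itemize}
Finally, every representation of $\cU$ is a direct integral of the charge automorphisms $\gamma_q$, $q\in\R$, and every factor representation is a multiple of one of them \cite{BMT,Mar}. The sector $\gamma_q$ has index $1$ and lowest weight $q^2/2$.

\subsection{Standard forms}

Let $\cN$ act in standard form on $\cH$, with conjugation $\cJ$ and natural cone $\cP$ \cite[Ch.~IX]{Tak}. Write $\xi a=\cJ a^*\cJ\xi$. The cone is self-dual, is fixed pointwise by $\cJ$, and is stable under $\xi\mapsto a\xi a^*$ for $a\in\cN$. If it comes from a cyclic and separating vector $\Psi$, it is the closure of $\Delta_\Psi^{1/4}\cN_+\Psi$.

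Every $\xi\in\cH$ has a polar decomposition $\xi=v\xi_R$, where $\xi_R\in\cP$ and $v\in\cN$ is a partial isometry whose initial projection is the support of $\xi_R$. Put $\xi_L=v\xi_Rv^*\in\cP$. Then $\xi_L$ and $\xi$ define the same functional on $\cN$, while $\xi_R$ and $\xi$ define the same functional on $\cN'$.

\section{Positivity and energy bounds}\label{sec:positivity}

\subsection{Doubling a half circle}

We first build representations by reflection. The gluing argument is a version of one in \cite[\S1]{BDH}, and does not use strong additivity.

\begin{Lemma}\label{lem:double}
Let $\cN$ act in standard form on a separable Hilbert space, with conjugation $\cJ$. Let $\sigma_+$ be a normal representation of $\cA(K_+)$ on that space, and define $\sigma_-(x)=\cJ\sigma_+(JxJ)\cJ$ for $x\in\cA(K_-)$. Suppose that $\sigma_+(\cA(I_+))\subset\cN$, and that $\sigma_+=\sigma_-$ on $\cA(B_1)$ and on $\cA(B_2)$. Then there is a representation $\sigma$ of $\cA$ with $\sigma_{K_\pm}=\sigma_\pm$. Every vector $\zeta=\cJ\zeta$ satisfies
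\begin{equation}\label{eq:double}
\ip{L_0^\sigma}_\zeta=\ip{T^\sigma(f_1)}_\zeta+\ip{T^\sigma(f_2)}_\zeta+2\ip{T^\sigma(f_+)}_\zeta=\ip{T^\sigma(f_1)}_\zeta+\ip{T^\sigma(f_2)}_\zeta+2\ip{T^\sigma(f_-)}_\zeta .
\end{equation}
\end{Lemma}

\begin{proof}
We claim that $\sigma_+(\cA(B))$ and $\sigma_-(\cA(\tilde B))$ commute when $B\subset K_+$ and $\tilde B\subset K_-$ are disjoint intervals. By additivity we may assume that each is contained in $B_1$, $B_2$ or a half circle. If one of them lies in $B_1$ or $B_2$, then both lie in the same interval $K_\pm$ and locality applies. Otherwise the two algebras lie in $\cN$ and $\cN'$.

Let $K$ be any interval. Choose an interval $D\subset K'$ whose closure lies in $K_+$ or in $K_-$; by symmetry suppose it is $K_+$. Choose an interval $S$ with closure in $K_+$, and a diffeomorphism $g$ supported in $S$, such that $gD\supset S^1\setminus K_-$. Then $gK\subset K_-$, and we define
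\[
\sigma_K(x)=\sigma_+(U(g))^*\,\sigma_-(\alpha_g(x))\,\sigma_+(U(g)),\qquad x\in\cA(K).
\]
If $B\subset K\cap K_+$, then $gB\subset K_+\cap K_-$, so $\sigma_K=\sigma_+$ on $\cA(B)$. If $B\subset K\cap S'$, then $B=gB\subset K_-$, and the claim gives $\sigma_K=\sigma_-$ on $\cA(B)$. Every point of $K$ has a neighborhood of one of these two kinds. By additivity, the $\sigma_K$ are therefore compatible with inclusions and extend $\sigma_\pm$.

Equation \eqref{eq:double} follows from \eqref{eq:sum}, since $T^\sigma(f_-)=\cJ T^\sigma(f_+)\cJ$.
\end{proof}

\subsection{The energy inequality}

Let $\cQ$ be a von Neumann algebra with a cyclic and separating vector $\Psi$. We give $\cA(I_+)\mathbin{\bar\otimes}\cQ$ the natural cone of $\Omega\otimes\Psi$.

\begin{Lemma}\label{lem:cone}
If $f\ge0$ is smooth and $f\circ r=f$, then $e^{-sT(f)}\otimes1$ preserves this cone for all $s\ge0$.
\end{Lemma}

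\begin{proof}
Let $\tilde\Delta=\Delta\otimes\Delta_\Psi$. For $y\in\cA(I_+)\mathbin{\bar\otimes}\cQ$ we have
\[
(e^{-sL_0}\otimes1)\,\tilde\Delta^{1/4}y(\Omega\otimes\Psi)=\tilde\Delta^{1/4}(\alpha_{\delta_s}\otimes\id)(y)(\Omega\otimes\Psi).
\]
For elementary tensors this is \eqref{eq:SW}, and both sides are continuous from the $\sigma$-weak to the weak topology. This proves the lemma for $f=1$.

Next let $f>0$. Define $g(\theta)=\lambda\int_0^\theta d\phi/f(\phi)$, with $\lambda>0$ chosen so that $g(2\pi)=2\pi$. This diffeomorphism commutes with $r$ and preserves $I_+$, and $U(g)T(f)U(g)^*-\lambda L_0$ is a scalar. Let $u$ be the standard unitary implementing $\alpha_g$ on $\cA(I_+)$. Then $w=u^*U(g)$ lies in $\cA(I_-)$. Since $JwJ$ is a multiple of $w$, it also lies in $\cA(I_+)$, so $w$ is a scalar. As $u\otimes1$ and its inverse preserve the cone, the lemma follows from the case $f=1$.

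For general $f\ge0$, the operators $T(f+\varepsilon)$ are bounded below by $-C_f$ and converge to $T(f)$ on a common core as $\varepsilon\downarrow0$. Hence their semigroups converge strongly, and the cone is closed.
\end{proof}

\begin{Lemma}\label{lem:BD}
Let $f$ be as in Lemma \ref{lem:cone} and let $X=T(f)\otimes1$. For every vector $\xi$ in the standard form of $\cN=\cA(I_+)\mathbin{\bar\otimes}\cQ$,
\[
\ip{X}_{\xi_L}+\ip{X}_{\xi_R}\le2\ip{X}_\xi .
\]
\end{Lemma}

\begin{proof}
Write $\xi=v\xi_R$ and $Z=e^{-s(X+C_f)}$. The standard form of $\cN\otimes M_2(\C)$ consists of $2\times2$ matrices of vectors. Its natural cone contains
\[
Y_\pm=\begin{pmatrix}v&0\\ \pm1&0\end{pmatrix}\begin{pmatrix}\xi_R&0\\0&0\end{pmatrix}\begin{pmatrix}v&0\\ \pm1&0\end{pmatrix}^*=\begin{pmatrix}\xi_L&\pm\xi\\ \pm\cJ\xi&\xi_R\end{pmatrix}.
\]
Lemma \ref{lem:cone}, applied to $\cQ\otimes M_2(\C)$, shows that $Z$ acting on each entry preserves this cone. Also $Z$ commutes with $\cJ$. By self-duality,
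\[
0\le\ip{Y_-,ZY_+}=\ip{Z}_{\xi_L}+\ip{Z}_{\xi_R}-2\ip{Z}_\xi .
\]
The three vectors have equal norms, so $\ip{1-Z}_{\xi_L}+\ip{1-Z}_{\xi_R}\le2\ip{1-Z}_\xi$. Divide by $s$ and let $s\downarrow0$, using monotone convergence.
\end{proof}

\begin{Theorem}\label{thm:energy}
For every interval $K$ there is a constant $C_K$, equal to $2$ for half circles, with the following property. For every representation $\pi$ and every unit vector $\xi\in\cH_\pi$ there is a unit vector $\xi_K\in\cH_0$ such that $\ip{\Omega,\xi_K}\ge0$,
\[
\ip{\xi_K,x\xi_K}=\ip{\xi,\pi_K(x)\xi}\quad(x\in\cA(K)),\qquad\text{and}\qquad \ip{L_0}_{\xi_K}\le C_K\ip{L_0^\pi}_\xi .
\]
\end{Theorem}

\begin{proof}
First take $K=I_-$. We may assume that $\pi$ is localized in an interval contained in $I_+\setminus(B_1\cup B_2)$, so that $\xi\in\cH_0$. Form $\xi_L$ and $\xi_R$ with respect to $\cN=\cA(I_+)$. Lemma \ref{lem:double} applies to $\sigma_+=\pi_{K_+}$ and gives a representation $\sigma$. The vacuum representation is also of the form described in that lemma. Now $T^\pi(f_+)$ is affiliated with $\cN$, and $T(f_-)$ with $\cN'$. So \eqref{eq:double} gives
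\begin{align*}
\ip{L_0^\sigma}_{\xi_L}&=\ip{T(f_1)}_{\xi_L}+\ip{T(f_2)}_{\xi_L}+2\ip{T^\pi(f_+)}_\xi,\\
\ip{L_0}_{\xi_R}&=\ip{T(f_1)}_{\xi_R}+\ip{T(f_2)}_{\xi_R}+2\ip{T(f_-)}_\xi .
\end{align*}
Add these and apply Lemma \ref{lem:BD} to $f_1$ and $f_2$. Since $\pi$ is the identity on $\cA(B_1)$, $\cA(B_2)$ and $\cA(I_-)$, equation \eqref{eq:sum} yields
\[
\ip{L_0^\sigma}_{\xi_L}+\ip{L_0}_{\xi_R}\le2\ip{L_0^\pi}_\xi .
\]
As $L_0^\sigma\ge0$, we can take $\xi_K=\xi_R$. It lies in the natural cone, so $\ip{\Omega,\xi_R}\ge0$.

In general choose a M\"obius transformation $g$ with $gK=I_-$, and put $\xi_K=U(g)^*(U^\pi(g)\xi)_{I_-}$. For half circles $g$ can be a rotation, which does not change the energy. Otherwise $U^\pi(g)^*L_0^\pi U^\pi(g)=T^\pi(k)$ for a M\"obius vector field $k$. For a large constant $b$, the vector field $b-k$ is strictly positive, hence M\"obius conjugate to a positive constant. So $T^\pi(k)\le bL_0^\pi$, with $b$ independent of $\pi$. The same applies to $g^{-1}$.
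\end{proof}

\begin{Corollary}\label{cor:vac}
If $\xi\in\cH_\pi$ is a unit vector with $L_0^\pi\xi=0$, there is an isometric intertwiner $\cH_0\to\cH_\pi$ taking $\Omega$ to $\xi$. If $\cA$ has a gap, there is an $\varepsilon>0$ such that every representation in which $L_0$ has spectrum in $[0,\varepsilon)$ contains the vacuum representation.
\end{Corollary}

\begin{proof}
By Theorem \ref{thm:energy}, $\xi_K=\Omega$ for all $K$. So $x\Omega\mapsto\pi_K(x)\xi$ extends to an isometry intertwining $\cA(K)$. These isometries agree for nested intervals, hence for all intervals. If $\cA$ has a gap, disintegration gives an $\varepsilon>0$ such that no $L_0^\pi$ has spectrum in $(0,\varepsilon)$. Any spectrum in $[0,\varepsilon)$ is then an eigenvalue at $0$.
\end{proof}

\subsection{Limits of representations}

Fix a free ultrafilter $\fF$ on $\mathbb N$, and let $(\pi_n)$ be a sequence of representations. Their Hilbert space ultraproduct consists of the bounded sequences $(\xi_n)$, modulo those with $\lim_\fF\|\xi_n\|=0$. It carries the operators $\Pi_I(x)=(\pi_{n,I}(x))$. Let $\mathcal D$ be the subspace of sequences for which $\|L_0^{\pi_n}\xi_n\|$ is also bounded, and let $\cH_\Pi$ be its closure. By a spectral cutoff, $\cH_\Pi$ contains every bounded sequence for which $\ip{L_0^{\pi_n}}_{\xi_n}$ is bounded.

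\begin{Proposition}\label{prop:limit}
The space $\cH_\Pi$ is invariant under $\Pi$, and the restriction of $\Pi$ to it is a direct sum of representations of $\cA$. For $(\xi_n)\in\cH_\Pi$ and $F\in C_0(\R)$,
\begin{equation}\label{eq:limit}
U^\Pi(g)(\xi_n)=(U^{\pi_n}(g)\xi_n),\qquad F(L_0^\Pi)(\xi_n)=(F(L_0^{\pi_n})\xi_n).
\end{equation}
\end{Proposition}

\begin{proof}
Let $\xi=(\xi_n)\in\mathcal D$ be a sequence of unit vectors, and let $K$ be an interval. The vectors $(\xi_n)_K$ of Theorem \ref{thm:energy} have bounded energy. They lie in a norm compact set, because $L_0$ has compact resolvent on $\cH_0$. Their limit along $\fF$ induces the state $\ip{\xi,\Pi_K(\cdot)\xi}$, which is therefore normal.

Now let $x\in\cA(I)$, with the closure of $I$ contained in $K$. Let $\chi_\varepsilon$ be a smooth approximate identity supported near $0$, and put $x_\varepsilon=\int\chi_\varepsilon(\theta)e^{i\theta L_0}xe^{-i\theta L_0}d\theta\in\cA(K)$. In every representation, the commutator of $x_\varepsilon$ with $L_0$ has norm at most $\|\chi_\varepsilon'\|_1\|x\|$. Hence $\Pi_K(x_\varepsilon)\xi\in\mathcal D$. Since $x_\varepsilon\to x$ strongly and boundedly, normality gives $\Pi_K(x_\varepsilon)\xi\to\Pi_I(x)\xi$. Thus $\cH_\Pi$ is invariant and each $\Pi_I$ is normal on it. Cyclic subrepresentations are separable, since the local algebras have separable preduals and countably many intervals suffice.

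The first formula in \eqref{eq:limit} holds because $U^\pi(g)$ is a product of local operators which does not depend on $\pi$. For $(\xi_n)\in\mathcal D$, the functions $\theta\mapsto e^{i\theta L_0^{\pi_n}}\xi_n$ are uniformly Lipschitz. So we may integrate the first formula against any $L^1$ function of $\theta$, and the second follows by density.
\end{proof}

We call the restriction of $\Pi$ to $\cH_\Pi$ the \emph{limit} of the $\pi_n$. It need not be separable. When we apply a result about representations to it, we do so on separable subrepresentations.

\section{Finite index subfactors and rationality}\label{sec:main}

\subsection{The two-interval representation}\label{sec:two}

Let $D$ be an interval whose closure lies in $I_-\setminus(\overline{B_1}\cup\overline{B_2})$. Let $G_1\supset B_1\cap I_-$ and $G_2\supset B_2\cap I_-$ be the components of $I_-\setminus\overline D$. Put
\[
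\cR_D=\cA(G_1)\vee\cA(G_2),\qquad \cN=\cA(I_+)\mathbin{\bar\otimes}\cA(I_+),\qquad \cJ=J\otimes J .
\]
Choose diffeomorphisms $g_k$ which fix $B_k$ pointwise and map $G_k$ onto $I_-$. By the split property, $x_1x_2\mapsto\alpha_{g_1}(x_1)\otimes\alpha_{g_2}(x_2)$ defines an isomorphism
\[
\cA(B_1\cup G_1)\vee\cA(B_2\cup G_2)\longrightarrow\cA(B_1\cup I_-)\mathbin{\bar\otimes}\cA(B_2\cup I_-).
\]
Both sides are type III factors on separable spaces, so it is implemented by a unitary $W:\cH_0\to\cH_0\otimes\cH_0$. We have
\begin{equation}\label{eq:W}
W\cR_DW^*=\cN',\qquad Wx_1W^*=x_1\otimes1,\qquad Wx_2W^*=1\otimes x_2\qquad(x_k\in\cA(B_k)).
\end{equation}
Since $\cA(I_+)\subset\cR_D'$, Lemma \ref{lem:double} applies to $\sigma_+=\Ad W$. We denote the resulting representation by $\sigma^D$. It satisfies
\begin{equation}\label{eq:sigma}
\sigma^D_{K_+}=\Ad W,\qquad \sigma^D_{I_-}(\cA(I_-))\subset\cN'=W\cR_DW^* .
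\end{equation}

\begin{Lemma}\label{lem:xiD}
Let $\xi_D=(W\Omega)_L$, and let $J_D$ be the modular conjugation of $(\cR_D,\Omega)$. Then $\ip{L_0^{\sigma^D}}_{\xi_D}\le C_{f_1}+C_{f_2}$, and for $x,y\in\cA(I_+)$,
\[
\ip{\xi_D,\sigma^D_{I_+}(x)\,\sigma^D_{I_-}(JyJ)\,\xi_D}=\ip{\Omega,xJ_DyJ_D\Omega}.
\]
\end{Lemma}

\begin{proof}
We use \eqref{eq:double}. The operator $WT(f_+)W^*$ is affiliated with $\cN$, so its expectation in $\xi_D$ is $\ip{T(f_+)}_\Omega=0$. By \eqref{eq:W} and Lemma \ref{lem:BD},
\[
\ip{T(f_1)\otimes1}_{\xi_D}\le2\ip{T(f_1)\otimes1}_{W\Omega}+C_{f_1}=2\ip{T(f_1)}_\Omega+C_{f_1}=C_{f_1}.
\]
The same holds for $1\otimes T(f_2)$. This proves the energy bound.

The vector $\xi_D$ is separating for $\cN$ and lies in the natural cone, so it is cyclic and has modular conjugation $\cJ$. Therefore the unitary $a\Omega\mapsto WaW^*\xi_D$, for $a\in\cR_D'$, carries $J_D$ to $\cJ$. This gives the second formula.
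\end{proof}

The energy bound does not depend on $D$.

\subsection{Rationality from a gap}

\begin{Proposition}\label{prop:approx}
Suppose that $\cA$ is strongly additive. For every $\varepsilon>0$ there is a $D$ such that $L_0^{\sigma^D}$ has spectrum in $[0,\varepsilon)$.
\end{Proposition}

\begin{proof}
Let $D(n)$ decrease to the point $-i$, and write $\cR_n$, $J_n$, $\sigma_n$, $\xi_n$ for the corresponding objects. By strong additivity the $\cR_n$ increase and generate $\cA(I_-)$.

We recall why $J_n\to J$ strongly. Let $\Delta_n$ and $\Delta_-$ be the modular operators of $\cR_n$ and $\cA(I_-)$. The forms of the $\Delta_n$ are restrictions of the form of $\Delta_-$ to increasing domains. The union of these domains is a form core, by Kaplansky's theorem. So $\Delta_n\to\Delta_-$ in the strong resolvent sense \cite[Thm.~S.16]{RS}. For $x\in\cR_m$ and $n\ge m$, the vectors $J_nx\Omega=\Delta_n^{1/2}x^*\Omega$ all have norm $\|x\Omega\|$. By resolvent convergence they tend weakly to $\Delta_-^{1/2}x^*\Omega=Jx\Omega$, which has the same norm. Hence they converge in norm.

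Let $\Pi$ be the limit of the $\sigma_n$. By Lemma \ref{lem:xiD}, $\xi=(\xi_n)$ lies in $\cH_\Pi$, and
\[
\ip{\xi,\Pi_{I_+}(x)\Pi_{I_-}(y)\xi}=\omega(xy)\qquad(x\in\cA(I_+),\ y\in\cA(I_-)).
\]
So $xy\Omega\mapsto\Pi_{I_+}(x)\Pi_{I_-}(y)\xi$ extends to an isometry which intertwines $\cA(I_+)$ and $\cA(I_-)$. By strong additivity and the normality of $\Pi$, it intertwines every $\cA(K)$. It follows that $L_0^\Pi\xi=0$. Take a continuous $F$ supported in $(-\varepsilon,\varepsilon)$ with $F(0)=1$. By \eqref{eq:limit}, $F(L_0^{\sigma_n})\xi_n\ne0$ for some $n$.
\end{proof}

\begin{Theorem}\label{thm:gap}
A conformal net is rational if and only if it is strongly additive and has a gap.
\end{Theorem}

\begin{proof}
A rational net is strongly additive and has finitely many irreducible representations. By Corollary \ref{cor:vac}, all but the vacuum have $h_\pi>0$. So there is a gap.

Conversely, suppose that $\cA$ is strongly additive and has a gap. By Proposition \ref{prop:approx} and Corollary \ref{cor:vac}, there are a $D$ and an isometric intertwiner $v$ from the vacuum representation to $\sigma^D$. Put
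\[
\cM=\cR_D',\qquad \cM_0=\cA(I_+)\vee\cA(D),\qquad \Theta(a)=v^*WaW^*v\quad(a\in\cM).
\]
By \eqref{eq:sigma}, $\Theta(a)$ commutes with $\cA(I_-)$, and $\Theta$ is the identity on $\cA(I_+)$. So $\Theta$ is a normal conditional expectation of $\cM$ onto $\cA(I_+)$.

Strong additivity gives $\cA(I_+)'\cap\cM=\cA(D)$. The support $e$ of $\Theta$ commutes with $\cA(I_+)$, so it lies in the type III factor $\cA(D)$. Choose an isometry $w\in\cA(D)$ with $ww^*=e$. Then $\Theta(w\,\cdot\,w^*)$ is a faithful normal expectation onto $\cA(I_+)$. The modular group of its composition with $\omega$ preserves $\cA(I_+)$. Hence it preserves the relative commutant $\cA(D)$, and hence $\cM_0$. By Takesaki's theorem \cite[Thm.~IX.4.2]{Tak} there is a faithful normal expectation $E:\cM\to\cM_0$.

A diffeomorphism which cyclically permutes the four intervals carries $\cM_0\subset\cM$ to $\cM'\subset\cM_0'$. So there is also a faithful normal expectation $E':\cM_0'\to\cM'$. These inclusions have trivial relative commutant, by strong additivity. For such an inclusion, any two normal faithful semifinite operator valued weights are proportional \cite{Haa}. So Kosaki's dual weight $E^{-1}:\cM_0'\to\cM'$ is a multiple of $E'$, and $E^{-1}(1)<\infty$. This says that $\cM_0\subset\cM$ has finite index \cite{Kos}. Therefore $\cA$ is rational.
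\end{proof}

\subsection{Monodromy and limits}

From now on we do not assume strong additivity. The next lemma extends the non-degeneracy of the braiding, proved for rational nets in \cite{KLM}, to arbitrary nets.

\begin{Lemma}\label{lem:nondeg}
If $\sm(\tau,\rho)=1$ for every irreducible representation $\rho$, then $\tau$ is a multiple of the vacuum representation.
\end{Lemma}

\begin{proof}
By symmetry $\sm(\rho,\tau)=1$ for all irreducible $\rho$, and by disintegration this holds for all $\rho$. Apply it to $\rho=\sigma^D$ for any $D$ as in Section \ref{sec:two}. Let $\tau_k$ be copies of $\tau$ localized in $D_k\subset G_k$, and let $u\in\Hom(\tau_1,\tau_2)$ be unitary. Since $u\in\cA(I_-)$, equation \eqref{eq:sigma} gives
\[
WuW^*=\sigma^D_{K_+}(u)=\sigma^D_{K_-}(u)\in W\cR_DW^*.
\]
Thus $u\in\cA(G_1)\vee\cA(G_2)$.

Choose an interval $G\supset\overline{G_1}$ whose closure is disjoint from $\overline{G_2}$, and identify $\cA(G)\vee\cA(G_2)$ with the tensor product. For $x\in\cA(G)$ we have $u(\tau_1(x)\otimes1)=(x\otimes1)u$. Let $w=(\id\otimes\varphi)(u)\in\cA(G_1)$ be the slice by a normal functional $\varphi$. Then $w\tau_1(x)=xw$ for $x\in\cA(G)$. The same holds for $x\in\cA(G_1')$, by locality. These two intervals cover the circle, so $w\in\Hom(\tau_1,\id)$. The slices of a unitary have no common kernel. Hence the ranges of the intertwiners $w^*$ span the space of $\tau_1$.
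\end{proof}

\begin{Proposition}\label{prop:transparent}
Let $\Pi$ be the limit of irreducible representations $\pi_n$ with $h_{\pi_n}\to0$. Then $\sm(\Pi,\rho)=1$ for every irreducible $\rho$ of finite index.
\end{Proposition}

\begin{proof}
Let $s,t$ be as in \eqref{eq:conj} for the copy $\rho_1$ localized in $D_1$. For any $\pi$ put
\[
z(\pi)=\pi_{D_1}(t)^*\,\sm(\pi,\rho)\,\pi_{D_1}(t).
\]
The monodromy commutes with $\pi\rho_1$, hence with $\pi\rho_1\bar\rho_1$. So $z(\pi)$ commutes with $\pi$, and each $z(\pi_n)$ is a scalar. Since $z(\pi)$ is a product of local operators which does not depend on $\pi$, the operator $z(\Pi)$ is the scalar $\lim_\fF z(\pi_n)$.

A sequence of unit lowest weight vectors lies in $\ker L_0^\Pi$. So $\Pi$ contains the vacuum representation, where $z=t^*t=1$. Therefore $z(\Pi)=1$. As $\sm=\sm(\Pi,\rho)$ is unitary and $\Pi(t)$ is an isometry, $\sm\,\Pi(t)=\Pi(t)$. Finally,
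\[
\sm=d\,\sm\,\Pi(\rho_1(s^*))\Pi(t)=d\,\Pi(\rho_1(s^*))\,\sm\,\Pi(t)=d\,\Pi(\rho_1(s^*)t)=1.\qedhere
\]
\end{proof}

\subsection{Currents from small lowest weights}

\begin{Lemma}\label{lem:split}
If $V_1$ contains a Hermitian vector $j\ne0$ with $j_0=0$, then $\cA\cong\cU\otimes\cB$ for a conformal net $\cB$ whose central charge is smaller by $1$.
\end{Lemma}

\begin{proof}
Normalize $j$ so that $[j_k,j_l]=k\delta_{k+l,0}$. Since $j_0=0$, we have $\cH_0=\cH_\cU\otimes\cH_\cB$, where $\cH_\cU$ is the Fock space of charge zero and the $j_k$ act on the first factor. The unitaries $e^{ij(f)}$ give $\cU(I)\otimes1\subset\cA(I)$. By Haag duality for both nets, $\cA(I)\subset\cU(I)\mathbin{\bar\otimes}B(\cH_\cB)$. The splitting theorem of Ge and Kadison \cite{GK} says that a von Neumann algebra between these two, with $\cU(I)$ a factor, has the form $\cU(I)\mathbin{\bar\otimes}\cB(I)$.

The coset construction gives $L_n=L_n^\cU\otimes1+1\otimes L_n^\cB$, where the $L_n^\cB$ form a unitary Virasoro representation of central charge $c-1$. Integrating it \cite{GW}, we get $U=U_\cU\otimes U_\cB$. The axioms of a conformal net for $\cB$ now follow from those for $\cA$ and $\cU$.
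\end{proof}

\begin{Proposition}\label{prop:current}
Let $\Pi$ be the limit of irreducible representations $\pi_n$ with lowest weights $0<h_n\to0$. Then at least one of the following holds.
\begin{enumerate}
\item $\Pi$ has a subrepresentation which does not contain the vacuum representation and in which $L_0$ has the eigenvalue $1$.
\item $V_1$ contains a Hermitian vector $j\ne0$ with $j_0=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We may assume that $h_n<1/2$. By \eqref{eq:limit}, the space $\cE=\ker L_0^\Pi$ consists of the classes of bounded sequences of lowest weight vectors. Define an isometry $S:\cE\to\ker(L_0^\Pi-1)$ by
\[
S(\xi_n)=\bigl((2h_n)^{-1/2}L_{-1}\xi_n\bigr).
\]
By Corollary \ref{cor:vac}, $\cE$ generates the largest subrepresentation of $\Pi$ which is a multiple of the vacuum. If $S\cE$ is orthogonal to this subrepresentation, then (1) holds.

Otherwise, for some local operator $x$, the sesquilinear form $\ip{\Pi(x)\xi',S\xi}$ on $\cE$ is non-zero. By polarization it is non-zero at $\xi'=\xi$ for some $\xi=(\xi_n)$, where the $\xi_n$ are unit lowest weight vectors. Let $v:\cH_0\to\cH_\Pi$ be the isometric intertwiner with $v\Omega=\xi$. Then
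\[
j=v^*S\xi
\]
is a non-zero element of $V_1$. We show in four steps that it satisfies (2).

\emph{Step 1: the first variation of the state.} For $X\in\cA(K)$ put
\[
\ell_K(X)=\lim_\fF\,(2h_n)^{-1/2}\bigl(\ip{\xi_n,\pi_{n,K}(X)\xi_n}-\omega(X)\bigr).
\]
Let $\zeta_n=(\xi_n)_K$ be as in Theorem \ref{thm:energy}, and let $a_n=\ip{\Omega,\zeta_n}\in[0,1]$. Since $L_0\ge1$ on $\Omega^\perp$,
\[
\|\zeta_n-\Omega\|^2=2(1-a_n)\le2(1-a_n^2)\le2C_Kh_n .
\]
So $(2h_n)^{-1/2}(\zeta_n-\Omega)$ has a weak limit $\zeta$ along $\fF$, with $\|\zeta\|^2\le C_K$, and $\ell_K(X)=\ip{\zeta,X\Omega}+\ip{\Omega,X\zeta}$. Thus $\ell_K$ is normal and $\ell_K(1)=0$. For half circles, $\|\ell_K\|\le2\sqrt2$. The $\ell_K$ are compatible with inclusions of intervals, and we drop the subscript.

\emph{Step 2: a harmonic function.} For $|z|<1$ let $g_z(w)=(w+z)/(1+\bar zw)$. For self-adjoint $X\in\cA(K)$ put $\Phi_X(z)=\ell(\alpha_{g_z}^{-1}(X))$. Up to a phase,
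\[
U^{\pi_n}(g_z)\xi_n=(1-|z|^2)^{h_n}\Bigl(\xi_n+\sqrt{2h_n}\sum_{k\ge1}\frac{z^k}{k!}L_{-1}^{k-1}\eta_n\Bigr),\qquad \eta_n=(2h_n)^{-1/2}L_{-1}\xi_n .
\]
We have $\|L_{-1}^{k-1}\eta_n\|^2=k!\,(2h_n+1)\cdots(2h_n+k-1)\le(k!)^2$, so the series converges uniformly in $n$. For fixed $k$ these vectors have bounded energy, so differentiating \eqref{eq:limit} gives $(L_{-1}^{k-1}\eta_n)=L_{-1}^{k-1}S\xi$. The prefactor is $1+O(h_n)$, and $\omega$ is M\"obius invariant. Keeping the terms of order $\sqrt{h_n}$, we obtain
\begin{equation}\label{eq:Phi}
\Phi_X(z)=\ell(X)+2\Re\sum_{k\ge1}\frac{z^k}{k}\ip{X\Omega,j_{-k}\Omega}.
\end{equation}

Let $p\in K'$. As $s\uparrow1$, the interval $g_{sp}^{-1}K$ shrinks to the point $-p$. So $\alpha_{g_{sp}}^{-1}(X)$ converges weakly to the scalar $\omega(X)$, and Step 1 gives $\Phi_X(sp)\to0$. For $p$ in a compact subset of $K'$ and $s$ near $1$, the interval $g_{sp}^{-1}K$ lies in a half circle. Hence $|\Phi_X(sp)|\le2\sqrt2\,\|X\|$ there.

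Now let $f$ be real and smooth. By \eqref{eq:Phi},
\begin{equation}\label{eq:period}
\lim_{s\uparrow1}\frac1{2\pi}\int_0^{2\pi}f'(\theta)\,\Phi_X(se^{i\theta})\,d\theta=2\Im\ip{X\Omega,j(f)\Omega}.
\end{equation}

\emph{Step 3: $j$ is Hermitian.} Write $j=j'+ij''$ with $j',j''$ Hermitian. Take $f$ non-zero and supported in $K'$. By dominated convergence the left side of \eqref{eq:period} vanishes. By locality, $\ip{X\Omega,j'(f)\Omega}$ and $\ip{X\Omega,j''(f)\Omega}$ are real. So the second is zero for all self-adjoint $X\in\cA(K)$. Hence $j''(f)\Omega=0$. As $\|j''(f)\Omega\|^2=\|j''\|^2\sum_{k\ge1}k|\hat f(k)|^2$, we get $j''=0$.

\emph{Step 4: $j_0=0$.} Let $I_1,I_2$ be intervals with disjoint closures. Let $x\in\cA(I_1)$ and $y\in\cA(I_2)$ be self-adjoint, with $x\Omega\in C^\infty(L_0)$, and put $X=xy$. An interval $K\supset I_1\cup I_2$ can pass through either of the two gaps. The function $\Phi_X$ is the same for both choices, because $\pi_{n,K}(xy)=\pi_{n,I_1}(x)\pi_{n,I_2}(y)$. So $\Phi_X$ tends to zero on both gaps.

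Take $f$ equal to $1$ near $\overline{I_1}$ and to $0$ near $\overline{I_2}$. By \eqref{eq:period}, the number $a=\ip{xy\Omega,j(f)\Omega}$ is real. The operator $j(f)$ commutes with $y$, so
\[
a=\ip{j(f)x\Omega,y\Omega}.
\]
The operator $j(f-1)$ commutes with $x$, and $j(f-1)\Omega=j(f)\Omega$. So
\[
a=\ip{y\Omega,j(f-1)x\Omega}=\bar a-\ip{y\Omega,j_0x\Omega}.
\]
Thus $\ip{y\Omega,j_0x\Omega}=0$. The vectors $y\Omega$ are total. So are the vectors $x\Omega$, since such $x$ can be obtained by smoothing over small rotations. Hence $j_0=0$.
\end{proof}

\subsection{Nets whose irreducible sectors have finite index}

\begin{Lemma}\label{lem:countable}
If $\cA$ has a gap and all its irreducible representations have finite index, then $\cA$ is rational.
\end{Lemma}

\begin{proof}
By the result of Longo and Xu quoted in Section \ref{sec:reps}, it suffices to show that there are at most countably many irreducible sectors. Represent each by some $\rho$ localized in $B_1$, and choose unitaries $v_\pm$ on $\cH_0$ with $\rho_{K_\pm}=\Ad v_\pm$. Pairs of unitaries form a separable metrizable space in the strong topology, and an uncountable subset of such a space has a non-isolated point. So if there are uncountably many sectors, there are irreducible $\rho$ and $\rho^{(n)}\not\cong\rho$ with $\rho^{(n)}_{K_\pm}(x)\to\rho_{K_\pm}(x)$ strongly for all $x\in\cA(K_\pm)$.

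Let $\bar\rho$ be a conjugate localized in $B_1$. It maps $\cA(K_\pm)$ into itself, so $\rho^{(n)}\bar\rho\to\rho\bar\rho$ in the same sense. By \eqref{eq:rot} the rotation groups converge strongly, and so the generators converge in the strong resolvent sense. The generator for $\rho\bar\rho$ has the eigenvalue $0$. Therefore, for large $n$, the generator for $\rho^{(n)}\bar\rho$ has spectrum in $[0,\varepsilon)$, with $\varepsilon$ as in Corollary \ref{cor:vac}. Then $\rho^{(n)}\bar\rho$ contains the vacuum, and Frobenius reciprocity gives $\rho^{(n)}\cong\rho$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (1). If $\cA$ has a gap, it is rational by Lemma \ref{lem:countable}. If not, choose irreducible $\pi_n$ with $0<h_{\pi_n}\to0$, and let $\Pi$ be their limit. By Proposition \ref{prop:transparent} and Lemma \ref{lem:nondeg}, $\Pi$ is a multiple of the vacuum representation. This excludes the first alternative of Proposition \ref{prop:current}. So Lemma \ref{lem:split} gives $\cA\cong\cU\otimes\cA_1$.

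The net $\cA_1$ again satisfies (1), because tensoring with the vacuum representation of $\cU$ preserves both irreducibility and the index. Its central charge is smaller by $1$. Central charges are non-negative, so after finitely many repetitions we reach a net with a gap, which is rational. This proves (2).

Assume (2), and let $\pi$ be irreducible. Its restrictions to the tensor factors commute with each other, so they are factor representations. Those of the copies of $\cU$ are multiples of automorphisms, and in particular are of type I. Hence $\pi\cong\gamma_{q_1}\otimes\cdots\otimes\gamma_{q_N}\otimes\sigma$ for an irreducible representation $\sigma$ of $\cB$. The index of $\pi$ is that of $\sigma$, which is finite and takes finitely many values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Suppose that $\cA$ is strongly additive and not rational. By Theorem \ref{thm:gap} it has no gap, so Proposition \ref{prop:current} applies. In the first alternative, disintegration gives an irreducible $\pi$, different from the vacuum, in which $L_0$ has the eigenvalue $1$. Then $h_\pi>0$ and $1\in h_\pi+\Z_{\ge0}$, so $h_\pi=1$. In the second, $\cA\cong\cU\otimes\cB$, and the tensor product of $\gamma_{\sqrt2}$ with the vacuum representation of $\cB$ has lowest weight $1$.
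\end{proof}

\section{Applications and outlook}\label{sec:applications}

\subsection{WZW models and sectors of infinite index}

We first recover the main theorem of \cite{Ten}. Let $\cA$ be the loop group net of a finite-dimensional simple complex Lie algebra at a positive integer level $k$. It is strongly additive \cite{Wa,TL}. Each of its irreducible representations comes from a positive energy representation of the loop group at level $k$ \cite[Thm.~26]{Hen}. The lowest weight is then given by the Sugawara formula, a fixed positive multiple of the Casimir eigenvalue of one of the finitely many integrable highest weights. So there is a gap. By Theorem \ref{thm:gap}, $\cA$ is rational and its Jones--Wassermann subfactors have finite index.

For these nets the two assertions, rationality and finiteness of all the indices, are in fact equivalent. This is an instance of a general statement.

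\begin{Corollary}
Let $\cA$ be a conformal net whose Lie algebra $V_1$ is semisimple or zero. Then $\cA$ is either rational or has an irreducible representation of infinite index.
\end{Corollary}

\begin{proof}
A tensor factor $\cU$ would contribute to the center of $V_1$. Apply Theorem \ref{thm:A}.
\end{proof}

For example, let $\cA$ be the fixed point net of $\cU$ under $j\mapsto-j$. It has $V_1=0$, and it is not rational because $\cU$ is not \cite{Lon}. So it has an irreducible sector of infinite index; compare \cite{Mar}. Thus condition (1) of Theorem \ref{thm:A}, unlike rationality, does not pass to subnets of finite index.

\subsection{Both conditions in Theorem \ref{thm:B} are needed}

The net $\cU$ is strongly additive \cite{BSM} and not rational, so the gap cannot be omitted. For the other condition we use the $\mathcal W_3$ nets of Carpi, Tanimoto and Weiner \cite{CTW}. They exist for all $c>2$, and are generated by $T$ and a Hermitian primary field $\mathsf W$ of weight $3$. It is shown in \cite{CTW} that they are not strongly additive, hence not rational, and that for smooth $g\ge0$ there are constants $C$ and $r_g$ with
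\begin{equation}\label{eq:local}
\|\mathsf W(g^2)\Psi\|\le C\,\|(T(g)+r_g)^2\Psi\|,\qquad\Psi\in C^\infty(L_0).
\end{equation}
The commutator $[\mathsf W(f),\mathsf W(g)]$ is a sum of a scalar, a smeared $T$, and a smeared $\Lambda$, where $\Lambda$ is the quasi-primary Virasoro field of weight $4$. The test functions which occur are bilinear differential expressions in $f$ and $g$. In particular \cite{BS},
\begin{equation}\label{eq:W3}
[\mathsf W_1,\mathsf W_{-1}]=\frac{32}{22+5c}\Lambda_0-\frac15L_0,
\end{equation}
and $\Lambda_0$ acts as $h^2+h/5$ on a Virasoro lowest weight vector of weight $h$. The resulting bound on $h$ is familiar for unitary modules. The point of the next proposition, which completes the proof of Theorem \ref{thm:B}, is that it holds for all representations of the net.

\begin{Proposition}
For $c>2$, every irreducible representation $\pi$ of the $\mathcal W_3$ net other than the vacuum has $h_\pi\ge(c-2)/32$.
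\end{Proposition}

\begin{proof}
Let $\xi$ be a unit lowest weight vector, of weight $h>0$. Fix an interval $I$ and a unitary $u:\cH_0\to\cH_\pi$ with $\pi_I=\Ad u$. Put $\zeta=u^*\xi$ and $\zeta_\varepsilon=\int\chi_\varepsilon(\theta)e^{i\theta L_0}\zeta\,d\theta\in C^\infty(L_0)$.

Let $X(f)$ be a closed smeared field with $\supp f\subset I$, and suppose that $\zeta$ lies in its domain. Let $f_\theta$ be the rotate of $f$ by a small angle $\theta$. By covariance of $\pi$, and because $\xi$ is an eigenvector of $L_0^\pi$, the vector $X(f_\theta)\zeta$ is defined and depends continuously on $\theta$. Since $X(f)e^{i\theta L_0}\zeta=e^{i\theta L_0}X(f_{-\theta})\zeta$, it follows that
\begin{equation}\label{eq:moll}
X(f)\zeta_\varepsilon\to X(f)\zeta .
\end{equation}

We apply this to the three fields. For $T(f)$ the domain condition holds because $\xi$ is smooth. For $\Lambda(f)$, use \cite[Thm.~C]{HT1} for the Virasoro subnet and the lowest weight representation generated by $\xi$. It shows that $\pi_I(\Lambda(f))$ acts on $\xi$ as the smeared field of that Virasoro module.

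For $\mathsf W$, let $g\ge0$ be supported in $I$. Then $\zeta$ lies in the domain of $T(g)^2$, for which $C^\infty(L_0)$ is a core. By \eqref{eq:local}, $\zeta$ lies in the domain of $\mathsf W(g^2)$. Every real $f$ supported in $I$ is a difference of two such squares: take $g_\pm=b\pm f/(4a)$, where $b\ge0$ is supported in $I$ and equals a large constant $a$ on $\supp f$. So \eqref{eq:moll} holds for all $\mathsf W(f)$, and $w(f)=\pi_I(\mathsf W(f))\xi$ is defined and linear in $f$.

Using a partition of unity, $w$ extends uniquely to a linear map on $C^\infty(S^1)$. By uniqueness it is rotation covariant. So $w_k=w(e^{ik\theta})$ lies in the eigenspace of $L_0^\pi$ for $h-k$, and $w_1=0$.

For $f,g$ supported in $I$, evaluate the commutation relation of $\mathsf W(f)$ and $\mathsf W(g)$ in the vector $\zeta_\varepsilon$, and let $\varepsilon\to0$. This expresses $\ip{w(\bar f),w(g)}-\ip{w(\bar g),w(f)}$ through the expectations of $T$ and $\Lambda$ in $\xi$. The identity is bilinear in $f$ and $g$. So it extends to all $f,g$, by a partition of unity in which any two supports lie in a common interval. From \eqref{eq:W3} we get
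\[
0\le\|w_{-1}\|^2-\|w_1\|^2=\frac{32}{22+5c}\Bigl(h^2+\frac h5\Bigr)-\frac h5=\frac{h\,(32h+2-c)}{22+5c}.\qedhere
\]
\end{proof}

\subsection{Outlook}

Theorem \ref{thm:A} is an exact classification, and Theorem \ref{thm:B} is sharp. They suggest a broader structure theorem, which we have not been able to prove or disprove.

\begin{Question}
Is every strongly additive conformal net the fixed point net of $\cU^{\otimes N}\otimes\cB$, with $\cB$ rational, under a compact group of automorphisms?
\end{Question}

Theorem \ref{thm:B} answers this for nets with a gap, and Theorem \ref{thm:A} for nets whose irreducible sectors all have finite index. In the remaining case, Proposition \ref{prop:current} produces a sector of lowest weight one. The step we lack is a proof that strong additivity forces that sector to have finite index.

\begin{thebibliography}{CKLW18}

\bibitem[BDH15]{BDH} A.~Bartels, C.~L. Douglas and A.~Henriques, Conformal nets I: coordinate-free nets, \emph{Int. Math. Res. Not.} (2015), 4975--5052.

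\bibitem[BDL07]{BDL} D.~Buchholz, C.~D'Antoni and R.~Longo, Nuclearity and thermal states in conformal field theory, \emph{Comm. Math. Phys.} 270 (2007); arXiv:math-ph/0603083.

\bibitem[BMT88]{BMT} D.~Buchholz, G.~Mack and I.~Todorov, The current algebra on the circle as a germ of local field theories, \emph{Nuclear Phys. B Proc. Suppl.} 5B (1988).

\bibitem[BS93]{BS} P.~Bouwknegt and K.~Schoutens, $\mathcal W$ symmetry in conformal field theory, \emph{Phys. Rep.} 223 (1993).

\bibitem[BSM90]{BSM} D.~Buchholz and H.~Schulz-Mirbach, Haag duality in conformal quantum field theory, \emph{Rev. Math. Phys.} 2 (1990).

\bibitem[Car03]{Car1} S.~Carpi, The Virasoro algebra and sectors with infinite statistical dimension, \emph{Ann. Henri Poincar\'e} 4 (2003).

\bibitem[Car04]{Car2} S.~Carpi, On the representation theory of Virasoro nets, \emph{Comm. Math. Phys.} 244 (2004).

\bibitem[CKLW18]{CKLW} S.~Carpi, Y.~Kawahigashi, R.~Longo and M.~Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} 254 (2018).

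\bibitem[CTW22]{CTW} S.~Carpi, Y.~Tanimoto and M.~Weiner, Local energy bounds and strong locality in chiral CFT, \emph{Comm. Math. Phys.} 390 (2022); arXiv:2103.16475.

\bibitem[DFK04]{DFK} C.~D'Antoni, K.~Fredenhagen and S.~K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, \emph{Lett. Math. Phys.} 67 (2004).

\bibitem[DL92]{DL} E.~B. Davies and J.~M. Lindsay, Non-commutative symmetric Markov semigroups, \emph{Math. Z.} 210 (1992).

\bibitem[FH05]{FH} C.~J. Fewster and S.~Hollands, Quantum energy inequalities in two-dimensional conformal field theory, \emph{Rev. Math. Phys.} 17 (2005).

\bibitem[FRS92]{FRS} K.~Fredenhagen, K.-H. Rehren and B.~Schroer, Superselection sectors with braid group statistics and exchange algebras II, \emph{Rev. Math. Phys.} Special Issue (1992).

\bibitem[GF93]{GF} F.~Gabbiani and J.~Fr\"ohlich, Operator algebras and conformal field theory, \emph{Comm. Math. Phys.} 155 (1993).

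\bibitem[GK96]{GK} L.~Ge and R.~Kadison, On tensor products of von Neumann algebras, \emph{Invent. Math.} 123 (1996).

\bibitem[GL96]{GL} D.~Guido and R.~Longo, The conformal spin and statistics theorem, \emph{Comm. Math. Phys.} 181 (1996).

\bibitem[Gui20]{Gui2} B.~Gui, Unbounded field operators in categorical extensions of conformal nets, preprint (2020).

\bibitem[Gui21]{Gui1} B.~Gui, Categorical extensions of conformal nets, \emph{Comm. Math. Phys.} 383 (2021).

\bibitem[GW85]{GW} R.~Goodman and N.~R. Wallach, Projective unitary positive-energy representations of $\Diff(S^1)$, \emph{J. Funct. Anal.} 63 (1985).

\bibitem[Haa79]{Haa} U.~Haagerup, Operator valued weights in von Neumann algebras II, \emph{J. Funct. Anal.} 33 (1979).

\bibitem[Hen19]{Hen} A.~Henriques, Loop groups and diffeomorphism groups of the circle as colimits, \emph{Comm. Math. Phys.} 366 (2019).

\bibitem[HT25]{HT1} A.~G. Henriques and J.~E. Tener, Every conformal net has an associated unitary VOA, arXiv:2507.20735.

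\bibitem[HT26]{HT2} A.~G. Henriques and J.~E. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.

\bibitem[KLM01]{KLM} Y.~Kawahigashi, R.~Longo and M.~M\"uger, Multi-interval subfactors and modularity of representations in conformal field theory, \emph{Comm. Math. Phys.} 219 (2001).

\bibitem[KLS88]{KLS} T.~Kennedy, E.~H. Lieb and B.~S. Shastry, Existence of N\'eel order in some spin-$\frac12$ Heisenberg antiferromagnets, \emph{J. Stat. Phys.} 53 (1988).

\bibitem[Kos86]{Kos} H.~Kosaki, Extension of Jones' theory on index to arbitrary factors, \emph{J. Funct. Anal.} 66 (1986).

\bibitem[Lon03]{Lon} R.~Longo, Conformal subnets and intermediate subfactors, \emph{Comm. Math. Phys.} 237 (2003).

\bibitem[LX04]{LX} R.~Longo and F.~Xu, Topological sectors and a dichotomy in conformal field theory, \emph{Comm. Math. Phys.} 251 (2004); arXiv:math/0309366.

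\bibitem[Mar26]{Mar} A.~Mar\'in-Salvador, The crossed braided tensor category of twisted and untwisted representations of the Heisenberg conformal net, arXiv:2608.02574.

\bibitem[Moo72]{Moo} C.~C. Moore, Groups with finite dimensional irreducible representations, \emph{Trans. Amer. Math. Soc.} 166 (1972).

\bibitem[MTW18]{MTW} V.~Morinelli, Y.~Tanimoto and M.~Weiner, Conformal covariance and the split property, \emph{Comm. Math. Phys.} 357 (2018).

\bibitem[OAI26]{OAI} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint, September 25, 2026, \texttt{github.com/openai/math}.

\bibitem[RS80]{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics I}, revised edition, Academic Press, 1980.

\bibitem[Sha00]{Sha} Y.~Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} 141 (2000).

\bibitem[Tak03]{Tak} M.~Takesaki, \emph{Theory of Operator Algebras II}, Springer, 2003.

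\bibitem[Ten19]{Ten} J.~E. Tener, Fusion and positivity in chiral conformal field theory, arXiv:1910.08257.

\bibitem[TL97]{TL} V.~Toledano Laredo, \emph{Fusion of positive energy representations of $L\mathrm{Spin}_{2n}$}, Ph.D. thesis, University of Cambridge, 1997.

\bibitem[Was98]{Wa} A.~Wassermann, Operator algebras and conformal field theory III, \emph{Invent. Math.} 133 (1998).

\bibitem[Wei06]{Wei} M.~Weiner, Conformal covariance and positivity of energy in charged sectors, \emph{Comm. Math. Phys.} 265 (2006); arXiv:math-ph/0507066.

\end{thebibliography}

\end{document}
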